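\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\Ex}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tN}{\widetilde N}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\artanh}{artanh}

\title{Local Access to Random Regular Graphs of Every Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A Local Access Generator answers queries about a huge random object without ever constructing it. We build one for the uniformly random simple $d$-regular graph on $n$ vertices, for every degree $d$. It answers adjacency and $i$-th neighbor queries in $\polylog(n)$ worst-case time and stores nothing between queries. Its answers to all queries, taken together, are within total variation distance $n^{-\omega(1)}$ of those of a uniform graph. As a consequence, random regular graphs of every degree can be sampled in polylogarithmic parallel time with nearly linear work.

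Our approach is joint sampling: we generate the graph together with the degrees of its vertices into a hierarchy of intervals. The main technical result is a polylogarithmic-time estimator, with negligible bias, for ratios of numbers of graphs with given degrees.
\end{abstract}

\section{Introduction and Our Results}

A sublinear algorithm that runs on a random graph sees very little of it, so it is wasteful to generate the whole graph first. Goldreich, Goldwasser and Nussboim~\cite{GGN10} began the study of huge random objects that are produced only where they are queried. We use the memoryless version of this model~\cite{BRY20,BCM24}.

\begin{definition}
A \textbf{memoryless Local Access Generator} (LAG) for a random object $G$ is an algorithm that answers queries using random access to a read-only tape of random bits, and keeps no state between queries. Each tape determines a table of answers to all queries. The \textbf{error} of the LAG is the total variation distance between this table and the table of true answers for $G$.
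\end{definition}

Small error means that the generator withstands any number of adaptive queries, even from an observer who reads the entire graph.

Generators with polylogarithmic query time are known for sparse Erd\H{o}s--R\'enyi graphs~\cite{NN07}, for more general graphs with independent edges~\cite{BRY20}, and for preferential attachment graphs~\cite{ELMR}. Some of these use memory, and some withstand only a limited number of queries. Each of these models is defined by a simple process that places edges one at a time. The uniform regular graph is defined instead by $n$ overlapping constraints. It was already considered in~\cite{GGN10}, but for bounded degree and against observers who make $\polylog(n)$ queries. We know of no earlier generator, with or without memory, that has polylogarithmic query time and small error for a degree such as $\sqrt n$ or $n/2$. We resolve this problem for all degrees.

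Our starting point is the \emph{joint sampling} idea of Biswas, Cao, Marcussen, Pyne, Rubinfeld, Shapira and Tauber~\cite{BCM24}. To give access to $G(n,p)$ together with a maximal independent set, they sample the set first and fill in the edges afterwards, by a rejection step that every query replays from the tape. We show that sampling a derived structure first helps even when only the graph is wanted.

\subsection{Our Results: Local Access to Regular Graphs}

Two natural approaches show where the difficulty lies. The configuration model is a random matching of $nd$ half-edges, so it can be accessed through a locally computable random permutation. However, it is simple with probability only about $e^{-(d^2-1)/4}$ for fixed $d$, and the probability tends to zero as $d$ grows. Alternatively, one can simulate a Markov chain locally, as in~\cite{BRY20} for colorings. But the set of updates that may affect a query grows exponentially with the number of sweeps. Our generator uses neither approach.

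\begin{theorem}\label{thm:main}
For all $0\le d<n$ with $nd$ even, there is a memoryless LAG for the uniformly random simple $d$-regular graph on $[n]$ that supports the following queries:
\begin{itemize}
\item $\mathtt{Exists}(u,v)$: whether $u$ and $v$ are adjacent;
\item $\mathtt{Nbr}(v,i)$: the $i$-th smallest neighbor of $v$;
\item $\mathtt{Count}(v,j)$: the number of neighbors of $v$ in $[j]$.
\end{itemize}
Each query takes $\polylog(n)$ time in the worst case, uniformly in $d$, and the error is $n^{-\omega(1)}$. The same holds for the uniform $d$-regular bipartite graph with two sides of size $n$.
\end{theorem}

In particular, on all but an $n^{-\omega(1)}$ fraction of tapes, all answers describe a single simple $d$-regular graph. We promise nothing about the answers on the remaining tapes. The exponent of the logarithm is a large constant, which we have not tried to optimize.

\subsection{Our Results: Parallel Sampling}

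Generating the \emph{whole} graph is a classical problem; see the survey~\cite{Gre21}. Markov chains give polynomial time for every $d$~\cite{JS90,CDG07}. In 2026, rapid mixing of the switch chain was established for all bipartite degree sequences~\cite{FQW26} and for all graphical sequences~\cite{Ope26}, with improved bounds for small degrees~\cite{Rob26}. Switching algorithms give exact samples in expected time $O(nd+d^4)$ when $d=o(\sqrt n)$~\cite{AGW21}. All of these algorithms are sequential. The parallel algorithm of~\cite{BKM17} gives every graph positive probability, but does not aim at the uniform distribution. Since our queries can be answered independently, we obtain an RNC sampler.

\begin{corollary}\label{cor:rnc}
For all $1\le d<n$ with $nd$ even, a PRAM can sample a $d$-regular graph on $[n]$, within distance $n^{-\omega(1)}$ of uniform, in $\polylog(n)$ time and $nd\cdot\polylog(n)$ work.
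\end{corollary}

\begin{remark}[Related techniques]
Sampling interval sums from the top of a binary tree goes back to~\cite{GGI02,GGN10}, and was extended to Gaussian and Poisson arrays in~\cite{MWXO23}. Our reference counts are the leading factors in the enumeration formulas of~\cite{MW90,CGM08,LW17}. Liebenau and Wormald~\cite{LW17} obtain such formulas from contracting recursions for edge probabilities, and switchings are used to derive moment identities in~\cite{BHKY20}. Both ideas appear in Section~\ref{sec:count}. Isaev and McKay~\cite{IM25} expand graph counts to any fixed order when the average degree is a power of the number of vertices. We need error $n^{-\omega(1)}$ on subgraphs whose size or degree may be only $\polylog(n)$, and we cannot afford to read their degree sequences. Solving linear equations by a random walk is due to von Neumann and Ulam (see~\cite{FL50}). The Poisson method for flipping a coin of bias $e^{-\mu}$ is also standard (see~\cite{BPR06}).
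\end{remark}

\section{Proof Overviews}

\subsection{Joint Sampling of the Graph and Its Partial Degrees}
Cut the vertex set in half, and sample for every vertex its number of neighbors in the first half. We call this vector a \emph{split}. Given the split, the graphs inside and between the halves are independent, and each is uniform with its own degree sequence. We recurse until a block of the adjacency matrix has $\polylog(n)$ edges, and then sample that block explicitly. A query meets only $O(\log n)$ blocks. The task is therefore to give local access to one split.

\subsection{Rejection Sampling Without Reading the Proposal}
The probability of a split is proportional to a product of graph counts, for which no formula is known. We propose a split from an explicit distribution whose interval sums can be sampled top-down. We then accept or reject the entire vector at once. The logarithm of the likelihood ratio depends on every coordinate, but very weakly on each. It is therefore concentrated, so a constant fraction of the proposals is accepted. It also has a bounded and almost unbiased estimator that reads only $\polylog(n)$ sums. This is enough to flip the acceptance coin with the right bias.

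\subsection{Estimating Ratios of Graph Counts}
Adding one edge to a degree sequence changes the number of graphs by a ratio of edge probabilities. A switching expresses each joint moment of the edge indicators as a linear combination of other moments. We show that these equations contract in two norms, and solve them by a random walk. One norm bounds the size of the estimate, and the other bounds its bias.

\section{Preliminaries}

We assume that $n$ is large, and set
\[
L=\lceil\log^2 n\rceil,\qquad D=L^{20},\qquad R=D^{40}.
\]
A quantity is \textbf{negligible} if it is $e^{-\Omega(L)}$, a property that survives multiplication by $\poly(n)$. \textbf{Efficient} means running in time $\polylog(n)$. All implicit constants are absolute. Real numbers, including logarithms of $z!=\Gamma(z+1)$, are computed to sufficiently many ($\polylog n$) bits, and we ignore the resulting negligible errors.

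\paragraph{Blocks and Sequences.}
A \textbf{block} is a pair $(U,W)$ of vertex intervals, called its sides. They are either equal (a \textbf{diagonal} block), or disjoint with sizes within a factor of $3$ (a \textbf{bipartite} block). The \textbf{pairs} of the block are the unordered pairs $av$ with $a\in U$, $v\in W$ and $a\ne v$. Let $P$ be their number and let $m=\max(|U|,|W|)$. Let $\Gamma(i)$ be the set of vertices that form a pair with $i$, and let $m_i=|\Gamma(i)|$.

A \textbf{sequence} $r$ assigns an integer $r_i\ge0$ to each vertex of the block, and $r(K)=\sum_{i\in K}r_i$. We require $r(U)=r(W)=E$ in a bipartite block and $r(U)=2E$ in a diagonal block, where the integer $E$ is the number of edges. Let $N(r)$ count the graphs on the pairs of the block with degrees $r$, and let $G_r$ be a uniform such graph. Algorithms access sequences through prefix sums. By binary search, they can also find the vertex that holds the $j$-th unit of $r$.

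\paragraph{Estimators.}
A real number $\vartheta$ is \textbf{$B$-estimable} if an efficient randomized algorithm outputs $Y$ such that $|Y|\le B$ always and $|\Ex Y-\vartheta|$ is negligible. We use two rules.
\begin{itemize}
\item A sum of $k\le\poly(n)$ terms, all $B$-estimable by one algorithm, is $kB$-estimable: estimate a random term and multiply by $k$.
\item If $\vartheta$ is $B$-estimable and $B\le1/2$, then $\log(1+\vartheta)$ is $2B$-estimable: output $\sum_{j\le L}(-1)^{j+1}Y_1\cdots Y_j/j$ for independent estimates $Y_1,\dots,Y_L$.
\end{itemize}

\paragraph{Sampling Algorithms.}
We use known samplers on small blocks.

\begin{fact}[\cite{JSV04,JS90,JMS92}]\label{fact:small}
A graph with a given realizable degree sequence on $k$ vertices can be sampled within distance $\delta$ of uniform in time $\poly(k,\log(1/\delta))$ in two cases: for bipartite graphs, and for general graphs when $(r_{\max}-r_{\min}+1)^2\le4r_{\min}(k-r_{\max}-1)$.
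\end{fact}

\begin{lemma}\label{lem:onedim}
Let $w>0$ be a function on an integer interval of length $\poly(n)$. Suppose that $\log w$ is efficiently computable, and that $w(j+1)/w(j)$ is a given rational function of bounded degree whose coefficients are rationals of $\polylog(n)$ bits. Then we can efficiently sample proportionally to $w$, with negligible error.
\end{lemma}
\begin{proof}
By locating the roots of a polynomial of bounded degree, cut the interval into $O(1)$ pieces on which $w$ is monotone. Discard the points where $w<e^{-L}\max w$. By binary search, cut the rest into $O(L)$ pieces on which $w$ varies by a factor of at most $4$. Now use at most $L$ rounds of rejection sampling from a piecewise constant upper bound.
\end{proof}

We also need binomial distributions with a non-integer number of trials. For real $\tau\ge2$ and integers $s,x$, put $y=x-s/2$ and
\[
f_{\tau,s}(x)=\frac{\tau!}{2^\tau\,(\tau/2+y)!\,(\tau/2-y)!}.
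\]
For $\tau=s$ this is the distribution $\mathrm{Bin}(s,1/2)$. In general it takes some negative values far out in the tails. The convolution identity below is a form of Dougall's bilateral sum.

\begin{lemma}\label{lem:realbin}
We have $\sum_xf_{\tau,s}(x)=1$ and $f_{\tau,s}*f_{\tau',s'}=f_{\tau+\tau',s+s'}$. For $0\le u\le\tau/4$, we have $\sum_{|y|>u}|f_{\tau,s}(x)|\le O(\tau)e^{-\Omega(u^2/\tau)}$. For $|y|\le\tau/4$, we have $f_{\tau,s}(x)\ge e^{-O(1+y^2/\tau)}/\tau$.
\end{lemma}
\begin{proof}
Cauchy's beta integral gives $f_{\tau,s}(x)=\frac1{2\pi}\int_{-\pi}^{\pi}\cos^\tau(\phi/2)\,e^{i\phi(x-s/2)}\,d\phi$. So these numbers are the Fourier coefficients of $\cos^\tau(\phi/2)e^{-i\phi s/2}$, which gives both identities and $|f_{\tau,s}|\le1$. The formula is even in $y$, and consecutive values have ratio $(\tau/2-y)/(\tau/2+y+1)$. This ratio is at most $e^{-\Omega(y/\tau)}$ for $0\le y\le\tau/2$, and has modulus at most $y/(y+2)$ for larger $y$. The tail bound follows. The lower bound is Stirling's formula.
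\end{proof}

\section{The Generator}

By complementing, we may assume $d\ge1$ and $p:=d/(n-1)\le1/2$. Fix the binary tree of intervals obtained by repeatedly halving $[n]$, with sizes rounded. The root block is $([n],[n])$, with $r_i=d$ for all $i$. For the bipartite statement, the root consists of the two sides and $p=d/n$; nothing else changes.

\subsection{Splits}

A block whose sequence has $E\le R$ is a \textbf{leaf}. For any other block, name the sides so that $|W|=m$, and let $W_1,W_2$ be the halves of $W$. Note that $m\ge\sqrt R=D^{20}$. The \textbf{split} of a graph on this block is the vector $x=(x_i)_{i\in U}$, where $x_i$ is the number of neighbors of $i$ in $W_1$.
\begin{itemize}
\item A bipartite block has children $(U,W_1)$ and $(U,W_2)$. Its split satisfies $x(U)=r(W_1)$. We call $U$ its only \textbf{class}.
\item A diagonal block has children $(W_1,W_1)$, $(W_2,W_2)$ and $(W_1,W_2)$. If $t$ edges join the two halves, then $x(W_1)=r(W_1)-t$, $x(W_2)=t$, and $t\equiv r(W_1)\pmod2$. Its \textbf{classes} are $W_1$ and $W_2$.
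\end{itemize}
An integer vector satisfying these constraints is \textbf{valid}. Together with $r$, it determines the degrees $r^c(x)$ in each child $c$. The split of $G_r$ has distribution
\begin{equation}\label{eq:pi}
\pi(x)\propto\prod_cN(r^c(x)).
\end{equation}
Given the split, the subgraphs on the children are independent and uniform.

\begin{definition}
The sequence of a non-leaf block is \textbf{typical} if
\begin{align}
|r_i-pm_i|&\le L(\sqrt{pm_i}+1)\quad\text{for all vertices $i$ of the block},\label{eq:T1}\\
|r(W_1)-r(W)/2|&\le L^2\sqrt E.\label{eq:T2}
\end{align}
The block is \textbf{heavy} if $pm\ge D$, and \textbf{light} otherwise. A valid vector $x$ is \textbf{admissible} if both of the following hold:
\begin{itemize}
\item every $i\in U$ has $|x_i-r_i/2|\le L^3\sqrt{pm}$ (heavy block) or $0\le x_i\le r_i$ (light block);
\item if the block is diagonal, then $|t-E/2|\le L^2\sqrt E$.
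\end{itemize}
\end{definition}

If $r$ is typical and $x$ is admissible, then every child has at least $E/5$ edges.

\begin{lemma}\label{lem:typical}
Except with negligible probability, a uniform $d$-regular graph satisfies \eqref{eq:T1} in every block, and has a typical sequence and an admissible split in every non-leaf block.
\end{lemma}

The \textbf{profile} of a vector at $i$ lists its sums over the tree intervals that contain $i$, within the side of $i$, and over their siblings. It consists of $O(\log n)$ numbers, and it determines the prefix sum up to $i$.

\begin{lemma}[Splitting Lemma]\label{lem:split}
Given access to a typical sequence $r$, we can efficiently compute a short \textbf{header} with the following properties. The header, the tape and $r$ determine a vector $x$ whose distribution is negligibly far from $\pi$ conditioned on admissibility. Given the header, the profile of $x$ at $i$ is efficiently computable from the tape and the profile of $r$ at the same vertex $i$.
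\end{lemma}

We first deduce our results from these two lemmas.

\subsection{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:rnc}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\textbf{Global Implementation.}
Starting from the root, split each non-leaf block using Lemma~\ref{lem:split}. In each leaf, delete the isolated vertices and sample a graph using Fact~\ref{fact:small} with $\delta=e^{-L}$. There are $O(n^2)$ blocks, and each has its own section of the tape. All subroutines are stopped at their time bounds, with an arbitrary output if they fail.

We check that Fact~\ref{fact:small} applies to a diagonal leaf that satisfies \eqref{eq:T1} and has $E\ge R/5$. If $pm\ge D$, the left side of its condition is $O(L^2pm)$, while the right side is $\Omega(pm^2)$ and $m\ge\sqrt{R/5}$. Otherwise the remaining degrees lie in $[1,2D]$, and at least $R/(5D)$ vertices remain. In both cases the condition holds.

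\textbf{Error.}
Replacing these samplers by exact ones gives an exactly uniform regular graph. Couple the two processes block by block, parents first. Suppose they have agreed so far and the current sequence $r$ is typical. Then they can be made to choose the same split, except with probability negligibly more than the $\pi$-probability of an inadmissible split. The leaves are coupled in the same way. By Lemma~\ref{lem:typical} and a union bound, the processes agree everywhere except with negligible probability.

\textbf{Local Implementation.}
To answer $\mathtt{Count}(v,j)$, follow the chain of $O(\log n)$ blocks that contain the entry $(v,j)$ of the adjacency matrix. Whenever the side containing $j$ is halved and $j$ lies in the second half, add $x_v$ to a counter. At the leaf, list the at most $2R$ non-isolated vertices by binary search, generate the leaf's graph, and add the neighbors of $v$ there that are at most $j$. The other two queries reduce to $O(\log n)$ calls to $\mathtt{Count}$.

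\textbf{Query Time.}
We compute the headers along the chain from the root down, and keep them until the query ends. A child's profile at $i$ is determined by its parent's profile at $i$ and, if $i\in U$, the profile of $x$ at $i$. So once the headers above a block are known, one profile of that block costs one efficient computation per ancestor. This recursion does not branch. Each header needs $\polylog(n)$ profiles, as does the leaf. The total time is $\polylog(n)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rnc}]
Run the $nd$ queries $\mathtt{Nbr}(v,i)$ in lockstep, and generate the tape lazily. At each step, sort the requested addresses together with those requested earlier, and assign fresh bits to the new ones. This adds a polylogarithmic factor to the time and the work.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:typical}}

By symmetry, the neighborhood of $i$ is a uniform $d$-subset of its possible neighbors. So $r_i$ is hypergeometric with mean $pm_i$, and Bernstein's inequality gives \eqref{eq:T1} in all blocks. Applied to a block and its children, \eqref{eq:T1} gives the required bounds on the $x_i$.

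Now fix a block, and let $\bar r$ be the average of $r$ on $W$. We claim that \eqref{eq:T1} implies $\sum_{w\in W}(r_w-\bar r)^2=O(L^2E)$. Indeed, if $pm_w\ge16L^2$ then $(r_w-pm_w)^2\le8L^2r_w$, and otherwise $r_w^2=O(L^2r_w)$.

Condition on the graph up to permutations of $W$, which does not affect this sum or $E$. Then $W_1$ is a uniform subset of $W$ of size $\lfloor m/2\rfloor$. Encode it by signs $s_w=\pm1$. These are independent signs conditioned on an event of probability at least $1/(m+1)$. We have
\[
r(W_1)-\frac{r(W)}2=\frac12\sum_ws_w(r_w-\bar r)+O(\bar r),
\]
and $\bar r\le\sqrt{2E}$ because $\bar r\le|W|$. Hoeffding's inequality gives \eqref{eq:T2}. In a diagonal block, $t-E/2=-\frac12\sum s_as_v$, where the sum is over the edges $av$. This quadratic polynomial has variance $E/4$ under independent signs. By hypercontractivity~\cite[Theorem 9.23]{OD14}, its modulus exceeds $L^2\sqrt E$ with probability $e^{-\Omega(L^2)}$. \qed

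\section{Sampling One Split}

\subsection{Main Structural Lemma}

For a sequence $r$ on any block, define
\[
\lambda=E/P,\qquad q=1-\lambda,\qquad\delta_i=r_i-\lambda m_i,\qquad\Delta=L^4\sqrt{\lambda m}.
\]

\begin{definition}
A sequence is \textbf{heavy} if $m\ge D^{19}$, $\lambda\le0.51$, $\lambda m\ge D/10$, and $|\delta_i|\le\Delta$ for all $i$. It is \textbf{light} if $E\ge R/10$ and $r_i\le5D$ for all $i$. The \textbf{reference count} $\tN$ and the \textbf{scale} $\eps$ are
\[
\text{heavy:}\quad\tN(r)=\binom PE^{-1}\prod_i\binom{m_i}{r_i},\qquad\eps=\frac D{m\sqrt{\lambda m}};
\]
\[
\text{light:}\quad\tN(r)=\frac{2^{\chi E}\,E!}{\prod_ir_i!},\qquad\eps=\frac{D^9}E.
\]
Here $\chi=1$ for a diagonal block and $\chi=0$ for a bipartite block. Put $\Phi(r)=\log\bigl(N(r)/\tN(r)\bigr)$.
\end{definition}

A sequence may be both heavy and light. In that case the context determines which definition is used.

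\begin{lemma}\label{lem:struct}
Heavy and light sequences have $N(r)>0$. Let $av$ be a pair, and suppose that $r$ and $r^+=r+\one_a+\one_v$ are both heavy or both light. Then $\Phi(r^+)-\Phi(r)$ is $O(\eps)$-estimable. In particular, its modulus is $O(\eps)$.
\end{lemma}

We prove this in Section~\ref{sec:count}. For the rest of this section, fix a non-leaf block with a typical sequence $r$.

If the block is heavy, then in the children of an admissible split every degree is within $O(L^3\sqrt{pm})$ of $p$ times its number of pairs. Every sequence on a child with this property is heavy. If the block is light, then $r_i\le2D$ for all $i$, and the children have light sequences. We use the corresponding $\tN$ for all children. Up to constants, their scale is $\eps=D/(m\sqrt{pm})$ in the heavy case and $\eps=D^9/E$ in the light case.

\subsection{The Proposal}

The reference counts factor over vertices:
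\[
\prod_c\tN(r^c(x))\propto\gamma(t)\prod_{i\in U}H_i(x_i).
\]
Here $H_i(x)=\binom{|\Gamma(i)\cap W_1|}{x}\binom{|\Gamma(i)\cap W_2|}{r_i-x}$ in a heavy block, and $H_i(x)=\binom{r_i}x$ in a light block. In a diagonal block, $\gamma(t)$ is the product of the three factors that depend only on the children's edge counts. In a bipartite block there is no $t$, and $\gamma=1$.

We approximate $H_i$ by a family that is closed under convolution. In a light block, let $\tau_i=r_i$ and $\zeta_i=1$. In a heavy block, $m_i$ is the same for all $i\in U$, and we set
\begin{gather*}
\alpha_i=\frac{r_i+1}2,\qquad\beta_i=\frac{m_i-r_i+1}2,\qquad\alpha_0=\frac{pm_i+1}2,\qquad\beta_0=\frac{m_i-pm_i+1}2,\\
\sigma_i=\frac{\alpha_i\beta_i+(\alpha_i-\alpha_0)^2}{\alpha_0+\beta_0},\qquad\tau_i=2\sigma_i-1,\\
g_i=\frac{|\Gamma(i)\cap W_1|-|\Gamma(i)\cap W_2|}2,\qquad\zeta_i=\frac{\beta_0+g_i}{\beta_0-g_i}.
\end{gather*}
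Since $\alpha_i+\beta_i=\alpha_0+\beta_0$, the quadratic terms in $\sigma_i$ cancel. So $\tau_i=\Theta(pm)$ is an \emph{affine} function of $r_i$, and $r(K)$ determines $\tau(K)$ for every interval $K\subseteq U$. Also $|g_i|\le1$, and $g_i$ and $\zeta_i$ are constant on each class.

For an interval $K$ within a class, define a distribution $\nu_K$. In a light block it is $\mathrm{Bin}(r(K),1/2)$. In a heavy block it is $f_{\tau(K),r(K)}$, restricted to $|y|\le\tau(K)/4$ and normalized. Write $\nu_i=\nu_{\{i\}}$ and $\nu=\bigotimes_i\nu_i$. The \textbf{proposal} is
\[
Q(x)\propto\gamma(t)\prod_{i\in U}\zeta_i^{x_i}\nu_i(x_i),
\]
on valid vectors, with $|t-E/2|\le L^2\sqrt E$ in the diagonal case.

\begin{lemma}\label{lem:proposal}
We have $Q(x)\le e^{O(L^4)}\nu(x)$ for all $x$, and a sample of $Q$ is admissible except with negligible probability. With negligible error, $Q$ can be sampled so that, given the class sums, the profile of $x$ at $i$ is efficiently computable from the tape and the profile of $r$ at $i$. The class sums are efficiently computable.
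\end{lemma}
\begin{proof}
If $K$ has halves $K_1,K_2$, then $\nu_{K_1}*\nu_{K_2}$ is within $e^{-\Omega(D)}$ of $\nu_K$ by Lemma~\ref{lem:realbin}. In a light block they are equal. Each class $K$ has $\tau(K)=\Theta(E)$. By \eqref{eq:T2} and the restriction on $t$, every permitted class sum is within $O(L^2\sqrt E)$ of $r(K)/2$. So it has probability at least $e^{-O(L^4)}$, both under $\nu_K$ and under $\nu$.

Now $Q$ is a mixture of copies of $\nu$ conditioned on permitted class sums, which gives the first claim. In a heavy block, $\nu$ violates the bound on some $x_i$ with probability $e^{-\Omega(L^6)}$, which gives the second.

To sample, first draw $t$ (if the block is diagonal) with weight $\gamma(t)\prod_K\zeta_K^{x(K)}\nu_K(x(K))$, where $K$ ranges over the classes. Then descend the tree of each class. Given $x(K)$, draw $x(K_1)$ with weight $\nu_{K_1}(x(K_1))\,\nu_{K_2}(x(K)-x(K_1))$, using tape reserved for $K$. Lemma~\ref{lem:onedim} applies to all these draws. If the class sum were drawn from $\nu_K$, exact top-down draws would produce the product distribution up to error $ne^{-\Omega(D)}$. Conditioning on the class sums multiplies this error by $e^{O(L^4)}$, so it stays negligible. For the same reason, the weights of $t$ have negligible relative error. Finally, the draws on the path to $i$ use only the profile of $r$ at $i$.
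\end{proof}

\subsection{The Likelihood Ratio}

By \eqref{eq:pi}, admissible vectors satisfy $\pi(x)\propto Q(x)e^{F(x)}$, where
\[
F(x)=\sum_c\Phi(r^c(x))+\sum_{i\in U}\psi_i(x_i),\qquad\psi_i(x)=\log\frac{H_i(x)}{\zeta_i^x\nu_i(x)}.
\]

\begin{claim}\label{clm:psi}
In the admissible range of $x_i$, we have $|\psi_i(x+1)-\psi_i(x)|=O(\eps)$.
\end{claim}
\begin{proof}
In a light block $\psi_i$ is constant. In a heavy block, drop the subscript $i$ and put $u=x-r_i/2+1/2$. Then
\[
\frac{H(x+1)}{H(x)}=\frac{\alpha-u}{\alpha+u}\cdot\frac{\beta+g-u}{\beta-g+u},\qquad\frac{\nu(x+1)}{\nu(x)}=\frac{\sigma-u}{\sigma+u}.
\]
So half of the increment of $\psi$ equals
\[
\artanh\frac u\sigma-\artanh\frac u\alpha-\artanh\frac{u-g}\beta-\artanh\frac g{\beta_0}.
\]
We have $\alpha,\sigma=\Theta(pm)$, $\beta=\Theta(m)$ and $|u|=O(L^3\sqrt{pm})$. Also $|\alpha-\alpha_0|=|\beta-\beta_0|=O(L\sqrt{pm})$, so $\sigma=\alpha\beta/(\alpha+\beta)+O(L^2p)$. Therefore
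\begin{align*}
u/\sigma-u/\alpha-u/\beta&=O\bigl(|u|L^2/(pm^2)\bigr),\\
\artanh(u/\alpha+u/\beta)-\artanh(u/\alpha)-\artanh(u/\beta)&=O\bigl(|u|^3/(\alpha^2\beta)\bigr),\\
\artanh(u/\beta)-\artanh((u-g)/\beta)-\artanh(g/\beta_0)&=O\bigl((u^2+1)/m^3+|\beta-\beta_0|/m^2\bigr).
\end{align*}
Each right side is $O\bigl(L^9/(m\sqrt{pm})\bigr)=O(\eps)$.
\end{proof}

\begin{lemma}\label{lem:F}
For admissible $x$ and $x'$, we have $|F(x)-F(x')|=O(\eps\|x-x'\|_1)$. Moreover, $F(x)-F(x')$ is $O(D^9)$-estimable from prefix sums of $r$, $x$ and $x'$.
\end{lemma}
\begin{proof}
Fix a child, and let $y,y'$ be its two sequences. We join them by $O(\|y-y'\|_1)$ steps, each adding or removing a pair. A unit can be moved from $a$ to $b$ on the same side by adding $bv$ and removing $av$, for any $v$ that forms pairs with both. After such moves, the remaining difference has a single sign. We eliminate it pair by pair, with one extra move when both units lie at the same vertex. Every degree, and the edge count, stays within $2$ of the range between its initial and final values. So all these sequences are heavy, or all are light. Lemma~\ref{lem:struct} and Claim~\ref{clm:psi} now give the first statement.

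For the second statement we need a path whose steps can be located efficiently. In a light block let $z=0$. In a heavy block, let $z$ be the sequence on the child with density $p-CL^3\sqrt{p/m}$ (rounded) and with degrees as equal as possible on each side. For a large constant $C$, all entries of $y-z$ and $y'-z$ are positive and $\Theta(L^3\sqrt{pm})$. Put $y^*=y+y'-z$. It suffices to estimate $\Phi(y^*)-\Phi(y)$ and, symmetrically, $\Phi(y^*)-\Phi(y')$.

List the $2k$ units of $y^*-y=y'-z$ in vertex order. In a bipartite child, pair the $j$-th units of the two sides. In a diagonal child, pair unit $j$ with unit $j+k$. These lie at different vertices, since no vertex holds more than $k$ units. Add the $k$ pairs to $y$ in order. The intermediate sequences are again all heavy or all light, and their prefix sums are computable from those of $y$ and $y'$. So $\Phi(y^*)-\Phi(y)$ is a sum of $k$ terms, each $O(\eps)$-estimable. In a heavy block $k=O(L^3m\sqrt{pm})$, and in a light block $k=O(E)$. In both cases $k\eps=O(D^9)$.

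The $\psi$ terms cancel in a light block. In a heavy block they form a sum of at most $m$ computable differences, each of size $O(\eps L^3\sqrt{pm})=O(D^2/m)$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:split}}

\textbf{Concentration.}
By Lemma~\ref{lem:F}, $F$ is Lipschitz in Hamming distance on the admissible vectors. In a heavy block, the Lipschitz constant is $O(D^2/m)$ and there are at most $m$ coordinates. In a light block, it is $O(D^{10}/E)$ and at most $2E$ coordinates are not identically zero. Extend $F$ to the support of $\nu$ with the same Lipschitz constant, and let $\bar F$ be its mean under $\nu$. Since $m\ge D^{20}$ and $E\ge D^{40}$, McDiarmid's inequality gives
\[
\nu\bigl(|F-\bar F|>1/2\bigr)\le e^{-\Omega(D^{16})}.
\]
Call $x$ \textbf{good} if it is admissible and $|F(x)-\bar F|\le1/2$. By Lemma~\ref{lem:proposal}, the admissible vectors that are not good have $Q$-mass $e^{-\Omega(D^{16})}$, and a sample of $Q$ is good except with negligible probability. By Lemma~\ref{lem:F}, $F$ varies by $O(D^9)$ over all admissible vectors. Hence $\pi$ conditioned on being good is negligibly far from $\pi$ conditioned on being admissible.

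\textbf{Rejection.}
Use separate sections of the tape to define proposals $x^0,x^1,\dots,x^L$. Except with negligible probability, all of them are good. Then $\mu_j=F(x^j)-F(x^0)$ lies in $[-1,1]$ for every $j$.

Let $Y$ be the average of $D^{20}$ estimates of $\mu_j$, truncated to $[-2,2]$. By Hoeffding's inequality, $\Ex Y$ is negligibly far from $\mu_j$. So we can flip coins of bias $(\mu_j+2)/4$, up to negligible error, by using a fresh $Y$ for each coin. Flip a $\mathrm{Poisson}(4)$ number of these coins, capped at $L$, and accept $x^j$ if they all show heads. Up to negligible error, the acceptance probability is
\[
\exp\Bigl(-4\Bigl(1-\frac{\mu_j+2}4\Bigr)\Bigr)=e^{\mu_j-2}\ge e^{-3}.
\]
For fixed $x^0$, this is proportional to $e^{F(x^j)}$. So some proposal is accepted except with negligible probability, and the first accepted one has the required distribution. The header consists of its index and its class sums. \qed

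\section{Proof of Lemma~\ref{lem:struct}}\label{sec:count}

We first check that $N(r)>0$. The Erd\H{o}s--Gallai and Gale--Ryser inequalities of index $j$ are trivial when $j$ exceeds the maximum degree, so consider smaller $j$. In a heavy sequence, the degrees on each side agree up to a factor $1+o(1)$. The left side of the inequality is then at most $0.52\,jm_i$, where $i$ is any vertex summed on that side, and the right side is at least $(1-o(1))jm_i$. In a light sequence, the left side is at most $25D^2$, and the right side is at least $E/(5D)-5D$.

Let $X_{av}$ be the indicator that $av$ is an edge. Adding $av$ is a bijection from the graphs with degrees $r$ that avoid $av$ to the graphs with degrees $r^+$ that contain it. Therefore
\begin{equation}\label{eq:ratio}
\frac{N(r^+)}{N(r)}=\frac{1-\Ex_r[X_{av}]}{\Ex_{r^+}[X_{av}]}.
\end{equation}
It remains to estimate edge probabilities very accurately.

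\subsection{The Switching Identity}

Fix a pair $av$ and a set $Z\ni a,v$ of $O(L)$ vertices. Put $U_0=U\setminus Z$, $W_0=W\setminus Z$, and $\Omega=\{(b,w)\in U_0\times W_0:b\ne w\}$. Define
\[
A_1=\sum_\Omega X_{bw}(1-X_{aw})(1-X_{bv}),\qquad A_0=\sum_\Omega X_{aw}X_{bv}(1-X_{bw}).
\]
Exchanging the edges $av,bw$ for $aw,bv$ preserves all degrees. So, for every function $\varphi$ of the pairs inside $Z$ other than $av$,
\begin{equation}\label{eq:switch}
\Ex[\varphi X_{av}A_1]=\Ex[\varphi(1-X_{av})A_0].
\end{equation}

Let $\xi_{ij}=X_{ij}-\lambda$, and write $\xi_S=\prod_{ij\in S}\xi_{ij}$. For light sequences we do not center: there we redefine $\lambda=0$, $q=1$ and $\delta_i=r_i$. In both cases
\[
\sum_{j\in\Gamma(i)}\xi_{ij}=\delta_i,\qquad\xi_{ij}^2=\lambda q+(q-\lambda)\xi_{ij}.
\]
Abbreviate $\xi_{av},\xi_{aw},\xi_{bw},\xi_{bv}$ to $\xi_1,\xi_2,\xi_3,\xi_4$. The $(b,w)$ term of $X_{av}A_1-(1-X_{av})A_0$ expands to
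\[
\lambda q(\xi_1+\xi_3-\xi_2-\xi_4)+(q-\lambda)(\xi_1\xi_3-\xi_2\xi_4)-\xi_1\xi_3(\xi_2+\xi_4)+\xi_2\xi_4(\xi_1+\xi_3).
\]
To sum this over $\Omega$, put $I_i=\sum_{j\in\Gamma(i)\setminus Z}\xi_{ij}=\delta_i-\sum_{z\in\Gamma(i)\cap Z}\xi_{iz}$. The degree constraints give
\begin{align*}
J&:=\sum_\Omega\xi_3=\delta(U)-J',\qquad\text{where }J'=\sum_{z\in U\cap Z}\delta_z+\sum_{z\in W\cap Z}I_z,\\
\Pi&:=\sum_\Omega\xi_2\xi_4=I_aI_v-\chi\sum_{w\in W_0}\xi_{aw}\xi_{wv},\\
Y&:=\sum_\Omega\xi_3(\xi_2+\xi_4)=\sum_{w\in W_0}\xi_{aw}I_w+\sum_{b\in U_0}\xi_{bv}I_b.
\end{align*}
With $T=\sum_\Omega\xi_2\xi_3\xi_4$, we obtain
\begin{multline}\label{eq:expand}
X_{av}A_1-(1-X_{av})A_0=\lambda q|\Omega|\Bigl(\xi_{av}-\frac{I_a}{|W_0|}-\frac{I_v}{|U_0|}\Bigr)+\lambda qJ\\
+(q-\lambda)(\xi_{av}J-\Pi)+\xi_{av}(\Pi-Y)+T.
\end{multline}
Given a nonempty set $S$ of pairs, we apply this as follows: pick $av\in S$, put $S_0=S\setminus\{av\}$, let $Z$ be the set of endpoints of $S$, and take $\varphi=\xi_{S_0}$.

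\subsection{Solving the Identities by a Random Walk}

We write polynomials in multilinear form $h=\sum_Sh_S\xi_S$, and set $\|h\|_\omega=\sum_S|h_S|\omega^{|S|}$. The \textbf{mean} of a randomly drawn polynomial is its expected value over both the draw and the graph.

\begin{lemma}\label{lem:walk}
Let $1/\poly(n)\le\eta\le\theta\le1$. Suppose that for every set $S$ with $1\le|S|\le3L$:
\begin{enumerate}
\item $|\Ex\xi_S|\le\theta^{|S|}$;
\item we can efficiently draw a polynomial $h^S$ of degree at most $|S|+2$ and mean $\Ex\xi_S$, which always satisfies $\|h^S\|_\eta\le\eta^{|S|}$ and $\|h^S\|_\theta\le0.998\,\theta^{|S|}$.
\end{enumerate}
If we can efficiently draw a polynomial $h$ of degree at most $3$ with $\|h\|_\eta\le B\le1$, then its mean is $B$-estimable.
\end{lemma}
\begin{proof}
To \emph{thin} a polynomial, choose one term with probability proportional to its $\eta$-norm, and divide that term by this probability. Thinning preserves the mean and the $\eta$-norm, and it preserves the $\theta$-norm in expectation.

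Thin $h$, and then repeat the following $L$ times. If the current term $c\,\xi_S$ has $S\ne\emptyset$, replace it by a thinning of $c\,h^S$. At the end, output $c$ if $S=\emptyset$, and output $0$ otherwise. The degree never exceeds $2L+3\le3L$. The $\eta$-norm never increases, so the output has modulus at most $B$. The bias comes only from the runs that end with $S\ne\emptyset$. By the first hypothesis and then the second, it is at most
\[
\Ex\bigl[|c|\,\theta^{|S|}\,;\,S\ne\emptyset\bigr]\le0.998^L\,\Ex\|h\|_\theta\le0.998^L(\theta/\eta)^3,
\]
which is negligible.
\end{proof}

\subsection{Light Sequences}

Discard the isolated vertices, so that each side has at most $M:=r(U)=\Theta(E)$ vertices. Take $\eta=\theta=D^3/M$. In every graph we have $A_1\ge M-O(D^2)$ and $A_0\le25D^2$. So \eqref{eq:switch} gives $\Ex X_S\le\eta\,\Ex X_{S_0}$, and the first hypothesis of Lemma~\ref{lem:walk} follows by induction.

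Since $\lambda=0$ and $\delta(U)=M$, equations \eqref{eq:switch} and \eqref{eq:expand} give
\begin{equation}\label{eq:light}
M\,\Ex X_S=\Ex\bigl[X_{S_0}\Pi+X_S(J'-\Pi+Y)-X_{S_0}T\bigr].
\end{equation}
To draw $h^S$, divide the polynomial in brackets by $M$, and replace each sum over $b$ or $w$ by one random term. We choose each such vertex with probability proportional to its degree, and divide by that probability, which costs a factor of at most $M$. Terms outside the range of summation count as zero.

Multiplying by a variable does not increase the $\eta$-norm. So multiplication by each of the following increases the norm by at most the stated factor:
\begin{gather*}
I_i:\ O(D),\qquad J':\ O(LD),\qquad\Pi:\ O(D^2+M\eta^2)=O(D^2),\\
Y:\ O(M\eta D)=O(D^4),\qquad T:\ M^2\eta^3=D^6\eta.
\end{gather*}
Hence $\|h^S\|_\eta/\eta^{|S|}=O\bigl(D^2/(M\eta)+D^6/M\bigr)=o(1)$, which is the second hypothesis.

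For $S=\{av\}$ we have $I_aI_v=(r_a-X_{av})(r_v-X_{av})$. So all terms of the bracket in \eqref{eq:light}, other than the constant $r_ar_v$, have total norm $O(D^6\eta)=O(\eps)$. By Lemma~\ref{lem:walk},
\[
\Ex X_{av}=\frac{r_ar_v}M(1+\vartheta),\qquad\text{where $\vartheta$ is $O(\eps)$-estimable.}
\]
If $a$ or $v$ is isolated, then $\Ex X_{av}=0$. In either case $\Ex X_{av}$ is itself $O(\eps)$-estimable.

Finally, $\tN(r^+)/\tN(r)=r^+(U)/(r_a^+r_v^+)$. By \eqref{eq:ratio},
\[
\Phi(r^+)-\Phi(r)=\log(1-\Ex_rX_{av})-\log(1+\vartheta^+),
\]
where $\vartheta^+$ is the value of $\vartheta$ for $r^+$. This is $O(\eps)$-estimable, which proves Lemma~\ref{lem:struct} for light sequences.

\subsection{Heavy Sequences}

Here the first hypothesis of Lemma~\ref{lem:walk} needs a separate argument, which we give in the next subsection.

\begin{lemma}\label{lem:crude}
For every heavy sequence there is $\theta=\Theta(\lambda)$, with $\theta\le1$ and $\theta^2\le0.997\lambda q$, such that $|\Ex\xi_S|\le\theta^{|S|}$ whenever $|S|\le3L$.
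\end{lemma}

Take this $\theta$, and take $\eta=L^6\sqrt{\lambda/m}=o(\lambda)$. Since $\delta(U)=0$, equations \eqref{eq:switch} and \eqref{eq:expand} show that $\Ex\xi_S$ is the mean of
\begin{equation}\label{eq:heavy}
\xi_{S_0}\Bigl(\frac{I_a}{|W_0|}+\frac{I_v}{|U_0|}+\frac{J'}{|\Omega|}+\frac{(q-\lambda)\Pi}{\lambda q|\Omega|}\Bigr)
+\xi_S\,\frac{(q-\lambda)J'-\Pi+Y}{\lambda q|\Omega|}
-\frac{\xi_{S_0}T}{\lambda q|\Omega|}.
\end{equation}
To draw $h^S$, replace each sum over $b$ or $w$ by a uniformly random term times the number of terms.

\paragraph{Contraction.}
Let $\omega\in\{\eta,\theta\}$. Multiplying a monomial by a variable multiplies its $\omega$-norm by $\omega$ if the variable is new, and by $O(\lambda/\omega)$ in any case. We have $|Z|\lambda/\omega=O(\Delta)$. So multiplication by $I_z$, for $z\in Z$, costs a factor $O(\Delta)$, and multiplication by $J'$ costs $O(L\Delta)$.

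For $w\notin Z$, the polynomial $\xi_{aw}I_w=\delta_w\xi_{aw}-\sum_z\xi_{aw}\xi_{zw}$ involves no pair inside $Z$. It contains one square, from $z=a$, and its norm is $O(\Delta\omega+\lambda+L\omega^2)=O(\Delta\omega)$. The same holds for $\xi_{bv}I_b$. Hence, on monomials supported inside $Z$, multiplication by $Y$ costs $O(m\Delta\omega)$, by $\Pi$ costs $O(\Delta^2+m\omega^2)=O(\Delta^2)$, and by $T$ costs $|\Omega|\omega^3$.

Since $|\Omega|=\Theta(m^2)$ and $L\le\Delta\le\lambda m$, the three parts of \eqref{eq:heavy} give
\begin{equation}\label{eq:contract}
\frac{\|h^S\|_\omega}{\omega^{|S|}}\le O\Bigl(\frac\Delta{m\omega}\Bigr)+O\Bigl(\frac{\Delta^2+m\Delta\omega}{\lambda m^2}\Bigr)+\frac{\omega^2}{\lambda q}.
\end{equation}
For $\omega=\eta$, the three terms are $O(L^{-2})$, $O(L^{10}/m)$ and $O(L^{12}/m)$. For $\omega=\theta$, the first two are $o(1)$ and the last is at most $0.997$. So Lemma~\ref{lem:walk} applies.

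\paragraph{The edge probability.}
Let $S=\{av\}$, so that $I_a=\delta_a-\xi_{av}$ and $I_v=\delta_v-\xi_{av}$. Put
\[
u=\delta_a/m_a,\qquad u'=\delta_v/m_v,\qquad p_1=\lambda+u+u'+\frac{(q-\lambda)uu'}{\lambda q}.
\]
We have $\|J'\|_\eta=O(\Delta)$ and $\|\Pi-\delta_a\delta_v\|_\eta=O(\Delta\eta+\lambda+m\eta^2)=O(L^{12}\lambda)$. Also $|W_0|=m_a-O(1)$, $|U_0|=m_v-O(1)$ and $|\Omega|=m_am_v(1+O(1/m))$. So the first part of \eqref{eq:heavy} differs from the constant $p_1-\lambda$ by a polynomial of $\eta$-norm $O(\eta/m)$. By the bounds on the last two terms of \eqref{eq:contract}, the other two parts have norm $O(L^{12}\eta/m)=O(\lambda\eps)$. Thus $\Ex X_{av}-p_1$ is $O(\lambda\eps)$-estimable.

Now define
\[
p_*=\frac{q(\lambda+u)(\lambda+u')}{\lambda q+uu'},\qquad\text{so that}\qquad1-p_*=\frac{\lambda(q-u)(q-u')}{\lambda q+uu'}.
\]
Direct expansion gives
\[
p_1-p_*=\frac{uu'(p_1-\lambda)}{\lambda q+uu'}=O\Bigl(\frac{\Delta^3}{\lambda m^3}\Bigr)=O(\lambda\eps).
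\]
Since $p_*=\Theta(\lambda)$ and $1-p_*=\Theta(1)$, both $\log(\Ex X_{av}/p_*)$ and $\log\bigl((1-\Ex X_{av})/(1-p_*)\bigr)$ are $O(\eps)$-estimable.

\paragraph{The ratio.}
Mark the quantities that belong to $r^+$ with a superscript $+$. By \eqref{eq:ratio}, it remains to compare $(1-p_*)/p_*^+$ with
\[
\frac{\tN(r^+)}{\tN(r)}=\frac{(m_a-r_a)(m_v-r_v)}{(r_a+1)(r_v+1)}\cdot\frac{\lambda^+}q.
\]
We have $q-u=(m_a-r_a)/m_a$ and $\lambda^++u^+=(r_a+1)/m_a$, and likewise for $v$. So the logarithm of the quotient is exactly
\[
\log\Bigl(1+\frac{u^+u'^+}{\lambda^+q^+}\Bigr)-\log\Bigl(1+\frac{uu'}{\lambda q}\Bigr).
\]
This is efficiently computable. From $r$ to $r^+$, the numbers $u$ and $u'$ change by $O(1/m)$, and $\lambda$ changes by $O(1/m^2)$. So the difference is $O(\Delta/(\lambda m^2))=O(\eps)$. This proves Lemma~\ref{lem:struct} for heavy sequences.

\subsection{Proof of Lemma~\ref{lem:crude}}

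Suppose first that $\lambda\le1/20$. In every graph, $A_1\ge(1-2\lambda-o(1))\lambda|U||W|$ and $A_0\le(1+o(1))\lambda^2|U||W|$. By \eqref{eq:switch} and induction, $\Ex X_S\le(1.2\lambda)^{|S|}$. Hence $|\Ex\xi_S|\le\Ex\prod_{ij\in S}(X_{ij}+\lambda)\le(2.2\lambda)^{|S|}$, and $\theta=2.2\lambda$ works.

Now let $1/20<\lambda\le0.51$. We first show that any few pairs are nearly independent.

\begin{claim}\label{clm:pattern}
Each assignment of values to $j\le12L$ pairs has probability within a factor $(1\pm10^{-4})^j$ of its probability under independent $\mathrm{Bernoulli}(\lambda)$ variables.
\end{claim}
\begin{proof}
We begin with the bound $N(r)\ge\binom PEe^{-o(m^2)}$. By Chernoff bounds, at least half of the graphs with $E$ edges on the block have two properties. First, each vertex $i$ has degree within $m^{2/3}$ of $\lambda m_i$. Second, for any distinct $a,b$ on the same side, at least $m/100$ other vertices are adjacent to $a$ and not to $b$.

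We correct such a graph to have degrees $r$. While some $a$ has too many edges, there is a vertex $b$ on the same side with too few. Replace an edge $av$ by a non-edge $bv$, choosing a vertex $v$ that has played this role fewer than $m^{3/4}$ times. Since $\Delta\le m^{2/3}$, there are $O(m^{5/3})$ moves in all. So only $O(m^{11/12})$ vertices are ever excluded, and every neighborhood changes by $O(m^{3/4})$ vertices. A suitable $v$ therefore always exists. Each resulting graph arises from at most $m^{O(m^{5/3})}$ starting graphs, which proves the bound.

Fix a small constant $c>0$. Call a graph \emph{quasirandom} if $\sum_{b\in U',w\in W',b\ne w}X_{bw}$ is within $cm^2$ of $\lambda|U'||W'|$ for all $U'\subseteq U$ and $W'\subseteq W$. By Hoeffding's inequality and a union bound, all but an $e^{-\Omega(m^2)}$ fraction of the graphs with $E$ edges are quasirandom. By our bound on $N(r)$, so is $G_r$, except with probability $e^{-\Omega(m^2)}$. If $c$ is small enough, a quasirandom graph with degrees $r$ has
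\[
A_1=(1\pm10^{-6})\lambda q^2|U||W|,\qquad A_0=(1\pm10^{-6})\lambda^2q|U||W|.
\]

Now use induction on $j$. Apply \eqref{eq:switch}, with $\varphi$ the indicator of the assignment on the first $j-1$ pairs and $av$ the last pair. By induction $\Ex\varphi\ge e^{-O(L)}$, which dwarfs the contribution of graphs that are not quasirandom. So the conditional odds that $av$ is an edge are $(1\pm10^{-5})\lambda/q$, as required.
\end{proof}

The claim alone gives a bound of about $(2\lambda q)^{|S|}$, which just fails at $\lambda=1/2$. We gain a constant factor per pair from one more switching.

For each $av\in S$, choose its own two new vertices $b\in U$ and $w\in W$, and consider the cycle $av,aw,bw,bv$. These $|S|$ cycles share no pairs. If a cycle alternates between edges and non-edges, flipping it preserves the degrees and leaves the other cycles unchanged. Averaging over all such flips gives
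\[
\Ex\xi_S=\Ex\prod_{av\in S}\xi'_{av},
\]
where $\xi'_{av}=1/2-\lambda$ if the cycle of $av$ alternates, and $\xi'_{av}=\xi_{av}$ otherwise.

Under independent $\mathrm{Bernoulli}(\lambda)$ variables, each of the two alternating patterns has probability $\lambda^2q^2$. So the expectation of $|\xi'_{av}|$ is
\[
2\lambda q-\lambda^2q^2\bigl(1-|1-2\lambda|\bigr)=2\lambda q\bigl(1-\lambda q\min(\lambda,q)\bigr).
\]
By Claim~\ref{clm:pattern}, we may take $\theta$ to be $1.0001^4$ times this value. Since $4\lambda q\le1$ and $\lambda q\min(\lambda,q)\ge1/500$, we obtain $\theta^2/(\lambda q)\le1.0001^8\cdot0.998^2\le0.997$. \qed

\end{document}
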